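\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\II}{\mathrm{i}}
\newcommand{\p}{\partial}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RRe}{\operatorname{Re}}
\newcommand{\IIm}{\operatorname{Im}}

\begin{document}
\title[Branching sets of $\Z_2$-harmonic functions on $\R^n$]{The compact branching sets of non-degenerate $\Z_{2}$-harmonic functions on $\R^{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to isotopy, which compact submanifolds are branching sets of non-degenerate $\Z_2$-harmonic functions for the Euclidean metric on $\R^n$, $n\geq3$. After an arbitrarily small perturbation, every orientable submanifold of codimension two is the branching set of such a function with polynomial growth. In particular, every knot and link in $\R^3$ occurs. For non-orientable submanifolds the only obstruction is an Euler class. We also prove that the perturbation cannot be omitted, even for real analytic submanifolds and functions of unrestricted growth.
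\end{abstract}

\maketitle

\section{Introduction}\label{S_1}

Let $\Sigma\subset\R^n$, $n\geq3$, be a nonempty compact smooth submanifold of codimension two, without boundary. It may be disconnected or non-orientable. By Alexander duality, there is a unique flat real line bundle $L$ over $\R^n\setminus\Sigma$ with monodromy $-1$ around every meridian. A \emph{$\Z_2$-harmonic function with branching set $\Sigma$} is a section $f$ of $L$ such that $f,\nabla f\in L^2_{loc}(\R^n)$ and
\[
\Delta f=0\quad\text{on }\R^n\setminus\Sigma .
\]
Throughout, $\Delta$ is the Euclidean Laplacian.

Let $\zeta$ be a complex coordinate on the normal planes of $\Sigma$, and let $r=|\zeta|$. Donaldson \cite{Don21} showed that $f=\RRe(A\zeta^{1/2})+O(r^{3/2})$, and that
\[
f=\RRe(B\zeta^{3/2})+O(r^{5/2})\quad\text{if }A\equiv0 .
\]
The function is \textbf{non-degenerate} if $A\equiv0$ and $B$ vanishes nowhere. This is the condition needed for deformation theory \cite{Don21}, for branched deformations of special Lagrangians \cite{He23}, and for gluing \cite{Yan25b}. The coefficient $B$ is a section of a real rank two bundle $N^{-3/2}$ over $\Sigma$. Its fibre consists of the sections $\RRe(c\,\zeta^{3/2})$, $c\in\CC$, of $L$ over a punctured normal disc. We call $\Sigma$ \textbf{admissible} if $N^{-3/2}$ has a nowhere vanishing section, that is, if its (twisted) Euler class is zero.

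For fixed $\Sigma$, every harmonic polynomial $P$ determines a $\Z_2$-harmonic function with a single-valued branch near infinity satisfying
\begin{equation}\label{E_asym}
f=P+O(|x|^{2-n});
\end{equation}
see Sun \cite{Sun22} and Haydys--Mazzeo--Takahashi \cite{HMT23}. Requiring $A\equiv0$ turns this into a free boundary problem for $\Sigma$. Donaldson \cite{Don25} for $n=3$, and Yan \cite{Yan25a} for all $n\geq 3$, found non-degenerate solutions with quadratic growth whose branching sets are ellipsoids. Zhou \cite{Zho26} completed the parametrization of this family, and constructed a global solution along a parabola and a local one along a hyperbola. Chen--He--Yan \cite{CHY26} gave solutions of higher growth along round spheres. Li--Mashayekhi--Zhang \cite{LMZ26} proved that the Donaldson--Yan functions are the only solutions with smooth compact branching set that are asymptotic to a non-degenerate quadratic form.

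The closest result to ours is due to Chen--He--Salm \cite{CHS26}. They realize every $\Sigma$ with trivial normal bundle as the branching set of a non-degenerate function, but they change the metric on a compact set to do so. In this paper we keep the Euclidean metric and determine all the isotopy classes that occur. Let $\iota:\Sigma\to\R^n$ be the inclusion.

\begin{theorem}\label{T_main}
For a compact smooth submanifold $\Sigma\subset\R^n$ of codimension two, $n\geq3$, the following are equivalent.
\begin{enumerate}
\item $\Sigma$ is admissible.
\item $\Sigma$ is isotopic to the branching set of a non-degenerate $\Z_2$-harmonic function on $\R^n$.
\item Every $C^\infty$ neighborhood of $\Sigma$ contains the branching set of a non-degenerate $\Z_2$-harmonic function on $\R^n$ that satisfies \eqref{E_asym} for some harmonic polynomial $P$.
\end{enumerate}
These conditions hold whenever $\Sigma$ is orientable.

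If $\Sigma$ is admissible and real analytic, there are constants $c,C_l>0$ with the following property. For all large $d$, there is a function as in (3) with $\deg P\leq d$ and branching set $\gamma(\Sigma)$, where
\[
\|\gamma-\iota\|_{C^l(\Sigma)}\leq C_l\,e^{-cd}\quad\text{for all }l.
\]
\end{theorem}

The leading term at infinity can be prescribed as well.

\begin{prop}\label{P_main}
Let $\Sigma$ be admissible and let $\mathcal N$ be a $C^\infty$ neighborhood of $\Sigma$. There is $d_0$ such that, for every nonzero homogeneous harmonic polynomial $Q$ of degree $d\geq d_0$, there is a non-degenerate $\Z_2$-harmonic function $f$ with branching set in $\mathcal N$ and
\[
f=Q+O(|x|^{d-1}),\qquad |x|\to\infty .
\]
As $s\downarrow0$, the branching set of $s^df(x/s)$ shrinks to the origin, and this function converges to $Q$ locally uniformly on $\R^n\setminus\{0\}$. If $\Sigma$ is an ellipsoid in a hyperplane, one can take $d_0=3$.
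\end{prop}

\begin{remark}
Every link in $\R^3$ is orientable, so Theorem \ref{T_main} applies to it. For a surface in $\R^4$, the Euler classes of $N^{-3/2}$ and of the normal bundle $N$ lie in a free abelian group and satisfy $2e(N^{-3/2})=\pm3e(N)$. So a surface occurs up to isotopy exactly when each component has normal Euler number zero. The standard Klein bottle occurs, and by Whitney's congruence no projective plane does.
\end{remark}

It is natural to ask whether $\Sigma$ itself can be realized. Krummel's regularity theorem \cite{Kru14} shows that the branching set of a non-degenerate function is real analytic, so the question concerns analytic $\Sigma$. For these we show in Proposition \ref{P_local} that there is no local obstruction. Globally, however, the answer is negative.

\begin{theorem}\label{T_non}
Every $C^\infty$ neighborhood of an admissible $\Sigma$ contains a real analytic submanifold $\Sigma'$ with the following property. The only $\Z_2$-harmonic function on $\R^n$ with branching set $\Sigma'$ and $A\equiv0$ is the zero function. No growth condition is imposed.
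\end{theorem}

Thus branching sets and non-branching sets are both dense among admissible analytic submanifolds. To realize a given $\Sigma$ one must in general move either the metric, as in \cite{CHS26}, or the submanifold, as we do here. We do not estimate $d_0$ in terms of the topology of $\Sigma$, and we make no claim about zeros of $\ud f$ off the branching set.

The construction has three steps. We solve the equation near $\Sigma$, approximate the local solution by global ones, and move $\Sigma$ to restore the condition $A\equiv0$. This scheme is modelled on the work of Enciso and Peralta-Salas on level sets \cite{EP13}. The duality proof of quantitative Runge approximation is in the spirit of \cite{RS19}. The formula for the variation of $A$, and its use in a Nash--Moser argument on closed manifolds, are due to Donaldson \cite{Don21}. We need a version in analytic norms, which we prove using Angenent's parameter trick \cite{Ang90}. The same estimates give Theorem \ref{T_non}. For the thin obstacle problem, whose free boundary lies in a hyperplane, a related contrast between quadratic and higher growth appears in \cite{EY23,FY25}.

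\section{Fermi coordinates on the branched cover}\label{S_2}

In this section $\Sigma$ is real analytic and admissible. Analytic sections of $N^{-3/2}$ are dense in smooth ones, so we may fix an analytic nowhere vanishing section $b$. We write $r$ for the distance to $\Sigma$, $U_s=\{r<s\}$, and $\pi$ for the nearest point projection onto $\Sigma$. We fix a small $r_0>0$ such that $U_{8r_0}$ is a tubular neighborhood.

\subsection{Branched cover and adapted coordinates}

On each unit normal circle, $|b|$ attains its maximum at three points. Call an orthonormal normal frame $(e_1,e_2)$ \emph{adapted} if $e_1$ is one of them. Adapted frames are locally analytic, and any two differ by a constant element of $O(2)$. They give Fermi coordinates $(t,y)$, with $t\in\Sigma$ and $\zeta=y_1+\II y_2=re^{\II\theta}$.

The double branched cover defined by $L$ has smooth coordinates $(t,\eta)$, where $\eta^2=\zeta$. Sections of $L$ are odd functions on it. We write $\tilde U_s$ for the preimage of $U_s$. The coordinate $\eta$ is determined up to $\eta\mapsto c\eta$ and $\eta\mapsto c\bar\eta$, with $c$ a constant of modulus one. All constructions below are invariant under these changes. Pairs of coefficients such as $(A^+,A^-)$ are therefore sections of flat unitary bundles, and we treat them as $\CC^2$-valued functions.

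We shall move $\Sigma$ in complex directions as well as real ones. Let $\gamma:\Sigma\to\CC^n$ be smooth and $C^2$-close to $\iota$. Dot products and transposes are complex bilinear. The $n\times2$ matrix $E=(e_1,e_2)\circ\pi$ extends holomorphically to a complex neighborhood of $\Sigma$. Put
\[
\Lambda=\big(I-\ud\gamma\,(\ud\gamma^T\ud\gamma)^{-1}\ud\gamma^T\big)E(\gamma),\qquad
e^\gamma=(e_1^\gamma,e_2^\gamma)=\Lambda(\Lambda^T\Lambda)^{-1/2}.
\]
This is an orthonormal normal frame along $\gamma$. It is a holomorphic function of the $1$-jet of $\gamma$, and it is compatible with reparametrization.

Fix a cut-off $\chi_0$ equal to $1$ on $U_{r_0}$ and compactly supported in $U_{2r_0}$. Define
\[
F_\gamma(t,y)=\gamma(t)+e^\gamma(t)y,\qquad \Phi_\gamma=\mathrm{id}+\chi_0\,(F_\gamma-F_\iota).
\]
Let $X_1,\dots,X_n$ be the columns of $(\ud\Phi_\gamma)^{-1}$, viewed as vector fields, and set $\Delta_\gamma=\sum_jX_j^2$. This is the Laplace--Beltrami operator of $\ud\Phi_\gamma^T\ud\Phi_\gamma$, and it equals $\Delta$ outside $U_{2r_0}$. For real $\gamma$, the map $\Phi_\gamma$ is a diffeomorphism of $\R^n$ taking $\Sigma$ to $\gamma(\Sigma)$. It pulls $\Delta$ back to $\Delta_\gamma$, and $(t,y)$ are Fermi coordinates for $\gamma(\Sigma)$.

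\begin{lemma}\label{L_form}
On $U_{r_0}$ there is a smooth function $J(t,y)$, with $J(t,0)=1$, such that
\begin{equation}\label{E_form}
J^{1/2}\Delta_\gamma J^{-1/2}=\Delta_y+T=|\eta|^{-2}\p_\eta\p_{\bar\eta}+T .
\end{equation}
Here $T$ is a second order operator in $\p_{t_i}$ and $\p_\theta=\frac{\II}{2}(\eta\p_\eta-\bar\eta\p_{\bar\eta})$, with coefficients smooth in $(t,y)$. If $\gamma$ is analytic, so are $J$ and these coefficients.
\end{lemma}

\begin{proof}
Let $D_i=\p_{t_i}-(\p_{t_i}e_1^\gamma\cdot e_2^\gamma)\p_\theta$. The vectors $D_iF_\gamma$ are orthogonal to $e_1^\gamma$ and $e_2^\gamma$. Put
\[
g_{ij}=D_iF_\gamma\cdot D_jF_\gamma,\qquad J=\big(\det g(t,y)/\det g(t,0)\big)^{1/2}.
\]
Since $D_i$ and $\p_{y_a}$ preserve the measure $\ud t\,\ud y$,
\[
\Delta_\gamma=J^{-1}\sum_a\p_{y_a}J\p_{y_a}+(\det g)^{-1/2}\sum_{i,j}D_i(\det g)^{1/2}g^{ij}D_j .
\]
Conjugation by $J^{1/2}$ turns the first sum into $\Delta_y-J^{-1/2}\Delta_y(J^{1/2})$.
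\end{proof}

\subsection{Regularity and first variation}

Let $\DD$ be the completion of $C_c^\infty(\R^n\setminus\Sigma;L\otimes\CC)$ in the norm $\|\nabla u\|_{L^2}$. The Sobolev inequality for $|u|$ gives $\DD\subset L^{2n/(n-2)}$. Sections of $L$ are antiperiodic in $\theta$, which gives the Hardy inequality
\begin{equation}\label{E_hardy}
\int_{U_{r_0}}r^{-2}|u|^2\leq C\int_{U_{r_0}}|\nabla u|^2 .
\end{equation}
By \eqref{E_hardy} and a cut-off argument, every compactly supported section with $u,\nabla u\in L^2$ lies in $\DD$. An element of $\DD$ that is harmonic near infinity is $O(|x|^{2-n})$.

In divergence form, the coefficient matrix of $\Delta_\gamma$ is close to the identity. By the Lax--Milgram theorem, $\Delta_\gamma$ has an inverse $G_\gamma$ with values in $\DD$. Let $S=U_{3r_0}\setminus U_{2r_0}$. From now on, $\rho$ denotes an $L^2$ section of $L$ that vanishes outside $S$, and $\|\rho\|$ is its $L^2$ norm.

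\begin{lemma}\label{L_reg}
Let $h$ be a smooth odd function compactly supported in $\tilde U_{r_0}$. Suppose $u\in\DD$ satisfies $\Delta_\gamma u=\rho+h/r$ off $\Sigma$. Then $u$ is smooth on $\tilde U_{r_0}$. For each $l$ there is $m$ such that
\[
\|u\|_{C^l(\tilde U_{r_0/2})}\leq C\big(\|\rho\|+\|h\|_{C^m}\big),
\]
where $C$ depends on $\gamma$ only through a bound for $\|\gamma\|_{C^m}$.
\end{lemma}

\begin{proof}
By \eqref{E_hardy}, the section $h/r$ and its $t$-derivatives are locally bounded functionals on $\DD$. In particular $\|u\|_\DD$ is controlled. In the coordinates $(t,y)$, the operator is uniformly elliptic with smooth coefficients, and $L$ is invariant under translation in $t$. Difference quotients in $t$ therefore give local $H^1$ bounds for every $\p_t^\alpha u$.

Put $\psi=J^{1/2}u$. The Dirichlet integral in $y$ is conformally invariant, and odd functions of $\eta$ satisfy the Poincar\'e inequality on discs. So every $\p_t^\alpha\psi$ is locally in $L^2_tH^1_\eta$. Since a point in the plane has zero capacity, the equation
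\[
(\p_\eta\p_{\bar\eta}+|\eta|^2T)\psi=J^{1/2}h
\]
holds across $\eta=0$. The terms with two $\eta$-derivatives form an operator $\p_\eta\p_{\bar\eta}+O(|\eta|^2)\p_\theta^2$, which is elliptic in $\eta$ because $r_0$ is small. The other terms contain at most one $\eta$-derivative.

Suppose all $\p_t^\alpha\psi$ lie locally in $L^2_tH^s_\eta$. Interior elliptic estimates in $\eta$, with induction on $|\alpha|$, show that they all lie locally in $L^2_tH^{s+1}_\eta$. Each step uses finitely many derivatives of $h$ and $\gamma$. The Sobolev embedding completes the proof.
\end{proof}

Let $u=G_\gamma\rho$ and $\psi=J^{1/2}u$. Then $\psi$ is smooth and odd, and $\p_\eta\p_{\bar\eta}\psi=-|\eta|^2T\psi=O(|\eta|^3)$. Hence its Taylor expansion has the form
\begin{equation}\label{E_exp}
\psi=\tfrac12\big(A^+\eta+A^-\bar\eta+B^+\eta^3+B^-\bar\eta^3\big)+O(|\eta|^5).
\end{equation}
We write $A=(A^+,A^-)$ and $B=(B^+,B^-)$. Both are linear in $\rho$. For real $\gamma$ and $\rho$ we have $A^-=\overline{A^+}$ and $B^-=\overline{B^+}$. In that case $A^+$ is the coefficient $A$ of Section \ref{S_1} for $u\circ\Phi_\gamma^{-1}$, and if it vanishes then $B^+$ is the coefficient $B$.

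Suppose $\gamma$ depends holomorphically on parameters, as an element of every $C^m$. Then so does $u\in\DD$. By Lemma \ref{L_reg} the family $u$ is locally bounded in each $C^l(\tilde U_{r_0/2})$, so it is holomorphic in those spaces too. Thus $A$ and $B$ depend holomorphically on $\gamma$.

For $w:\Sigma\to\CC^n$, define
\[
w^\pm=w\cdot(e_1^\gamma\pm\II e_2^\gamma),\qquad B\star w=(B^+w^+,B^-w^-).
\]

\begin{lemma}\label{L_var}
There are $k\geq2$ and $\varepsilon,C>0$ such that the following holds for smooth $\gamma$ with $\|\gamma-\iota\|_{C^k}<\varepsilon$. We have $\|A\|_{C^0}+\|B\|_{C^0}\leq C\|\rho\|$. The derivative $\dot A$ of $A$ in a smooth direction $\dot\gamma=w$, with $\rho$ fixed, satisfies
\begin{equation}\label{E_var}
\big\|\dot A-\tfrac32B\star w\big\|_{C^0}\leq C\|A\|_{C^k}\|w\|_{C^k}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{L_reg} with $l=3$. For the second, consider the vector field $V=(\ud\Phi_\gamma)^{-1}\dot\Phi_\gamma$. Differentiating the constant $X_j\Phi_\gamma$ gives $\dot X_j=[V,X_j]$, so $\dot\Delta_\gamma=[V,\Delta_\gamma]$. Since $V$ vanishes near the support of $\rho$, differentiating $\Delta_\gamma u=\rho$ gives
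\[
\Delta_\gamma(\dot u-Vu)=0\quad\text{off }\Sigma .
\]
On $U_{r_0}$ we have $\dot\Phi_\gamma=w+\dot e^\gamma y$, and the matrix $(e^\gamma)^T\dot e^\gamma$ is antisymmetric. Therefore
\[
V=w^+\p_\zeta+w^-\p_{\bar\zeta}+V',
\]
where $V'$ is a combination of $\p_{t_i}$ and $\p_\theta$ with coefficients smooth in $(t,y)$.

Take a radial cut-off $\chi_1$ equal to $1$ on $U_{r_0/2}$ and compactly supported in $U_{r_0}$. Define
\[
p=\chi_1J^{-1/2}\Big(\frac{w^+A^+}{4\eta}+\frac{w^-A^-}{4\bar\eta}\Big),\qquad \hat u=\dot u-Vu+p .
\]
With $q=(VJ-\dot J)/2J$, we have near $\Sigma$
\begin{equation}\label{E_hat}
J^{1/2}\hat u=\dot\psi-V'\psi+q\psi-w^+\Big(\p_\zeta\psi-\frac{A^+}{4\eta}\Big)-w^-\Big(\p_{\bar\zeta}\psi-\frac{A^-}{4\bar\eta}\Big).
\end{equation}
By \eqref{E_exp}, the two expressions in parentheses are Lipschitz in $(t,\eta)$. They equal $\frac34B^+\eta$ and $\frac34B^-\bar\eta$ up to $O(|\eta|^3)$. Hence $\hat u\in\DD$.

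The functions $1/\eta$ and $1/\bar\eta$ are harmonic in $y$. The operator $T$ maps $a(t)/\eta$ to $1/\eta$ times a smooth function of $(t,y)$, and $|\eta|^2/\eta=\bar\eta$ is smooth. The same holds with $\bar\eta$ in place of $\eta$. By \eqref{E_form}, therefore,
\[
\Delta_\gamma\hat u=\Delta_\gamma p=h/r
\]
with $h$ as in Lemma \ref{L_reg}. Moreover $\|h\|_{C^m}\leq C\sum_\pm\|w^\pm A^\pm\|_{C^{m+2}}$, where $C$ involves finitely many derivatives of $\gamma$. For a sufficiently large fixed $k$, Lemma \ref{L_reg} now gives
\[
\|\hat u\|_{C^1(\tilde U_{r_0/2})}\leq C\|A\|_{C^k}\|w\|_{C^k}.
\]
The terms of $q\psi-V'\psi$ that are linear in $\eta,\bar\eta$ obey the same bound, because they involve only $A$ and $\p_tA$. Comparing the linear terms in \eqref{E_hat} proves \eqref{E_var}.
\end{proof}

\subsection{Analytic estimates}

Let
\[
\Omega_\delta=\{x+\tau: x\in\Sigma,\ \tau\in\CC^n,\ |\tau|<\delta\}.
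\]
Choose $\delta_0\in(0,1)$ so that $\Omega_{2\delta_0}$ is a tubular neighborhood of $\Sigma$ in $\CC^n$ to which $\pi$ extends holomorphically. Decreasing $\delta_0$, we arrange that the maps $\phi_\tau(x)=\pi(x+\tau)$ satisfy $\|\phi_\tau-\iota\|_{C^k(\Sigma)}<\varepsilon/2$ for $|\tau|<\delta_0$, and are diffeomorphisms of $\Sigma$ for real $\tau$.

Let $v$ be a function, or a section of a flat unitary bundle, on $\Sigma$. If $v\circ\pi$ extends holomorphically to $\Omega_\delta$, we denote the extension by $v$ as well. We then put $v_\tau(x)=v(x+\tau)$ for $x\in\Sigma$, and
\[
\|v\|_\delta=\sup_{\Omega_\delta}|v|,\qquad |v|_\delta=\sup_{|\tau|<\delta}\|v_\tau\|_{C^k(\Sigma)} .
\]
A finite value of either norm includes the assertion that the extension exists. Clearly $\|v\|_\delta\leq|v|_\delta$, and Cauchy's estimates give
\begin{equation}\label{E_cauchy}
|v|_{\delta-\sigma}\leq C\sigma^{-k}\|v\|_\delta\qquad(0<\sigma<\delta).
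\end{equation}
We write $A(v,\rho)$ and $B(v,\rho)$ for the coefficients associated with $\gamma=\iota+v$. We omit $\rho$ when it is fixed.

\begin{prop}\label{P_an}
Let $0<\delta\leq\delta_0$ and let $\rho$ be real. Suppose $v,w:\Sigma\to\R^n$ satisfy $|v|_\delta,|w|_\delta<\varepsilon/8$. Then $\|e^{\iota+v}\|_\delta\leq C$, and
\begin{align}
\|A(v)\|_\delta+\|B(v)\|_\delta&\leq C\|\rho\|,\label{E_1}\\
\|A(v+w)-A(v)\|_\delta+\|B(v+w)-B(v)\|_\delta&\leq C\|\rho\|\,|w|_\delta,\label{E_2}\\
\big\|A(v+w)-A(v)-\tfrac32B(v)\star w\big\|_\delta&\leq C|w|_\delta\big(|A(v)|_\delta+\|\rho\|\,|w|_\delta\big).\label{E_3}
\end{align}
The constant $C$ is independent of $\delta$, and $\star$ refers to the frame $e^{\iota+v}$.
\end{prop}

\begin{proof}
Let $\gamma=\iota+v$. The family $\gamma_\tau=\phi_\tau+v_\tau$, $|\tau|<\delta$, is holomorphic and satisfies the hypothesis of Lemma \ref{L_var}. Write $A[\gamma_\tau]$ for its coefficient.

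For real $\tau$, the map $\gamma_\tau=\gamma\circ\phi_\tau$ is a reparametrization of $\gamma$. The diffeomorphisms $\Phi_\gamma^{-1}\circ\Phi_{\gamma_\tau}$ are the identity outside $U_{2r_0}$, and they equal $(t,y)\mapsto(\phi_\tau(t),y)$ on $U_{r_0}$. They lift to the branched cover continuously in $\tau$, and they pull $\Delta_\gamma$ back to $\Delta_{\gamma_\tau}$. By uniqueness of solutions in $\DD$,
\[
A[\gamma_\tau](x)=A[\gamma](\pi(x+\tau))\qquad(\tau\text{ real}).
\]
The left side is holomorphic in $\tau$. So it extends $A[\gamma]\circ\pi$ to the complex ball of radius $\delta$ about each $x\in\Sigma$. If two such balls meet, their intersection is convex and contains an open subset of $\R^n$. The extensions therefore agree, and $A(v)_\tau=A[\gamma_\tau]$ for all $|\tau|<\delta$.

The same argument applies to $B$, to the frame, and to $v+w$ in place of $v$. This gives the bound for the frame, and Lemma \ref{L_var} gives \eqref{E_1}.

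Next fix $\tau$, and assume $w\neq0$. The function $s\mapsto A[\gamma_\tau+sw_\tau]\in C^0(\Sigma)$ is holomorphic and bounded by $C\|\rho\|$ on the disc $|s|<3\varepsilon/(8|w|_\delta)$. This disc has radius greater than $3$. The same is true for $B$. Cauchy's estimates give \eqref{E_2}, and they bound the second order Taylor remainder at $s=1$ by $C\|\rho\||w|_\delta^2$. Together with \eqref{E_var}, applied at $\gamma_\tau$, this gives \eqref{E_3}.
\end{proof}

\section{Construction}\label{S_3}

Until Section \ref{S_34}, $\Sigma$ and $b$ are as in Section \ref{S_2}, and all sections of $L$ are real.

\subsection{Local solutions}

\begin{prop}\label{P_local}
On some neighborhood of $\Sigma$ there is a $\Z_2$-harmonic function $f_0$ with $A\equiv0$ and $B=b$.
\end{prop}

\begin{proof}
Take $\gamma=\iota$, and regard $\eta$ and $\xi=\bar\eta$ as independent complex variables. By \eqref{E_form}, we must solve the Goursat problem
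\[
\p_\eta\p_\xi\psi+\eta\xi\,T\psi=0,\qquad \psi=\psi_0:=\tfrac12(b\eta^3+\bar b\xi^3)\quad\text{on }\{\eta\xi=0\}.
\]
Define inductively
\[
\psi_{j+1}(t,\eta,\xi)=-\int_0^1\!\!\int_0^1(ss')^{2j+1}(T\psi_j)(t,s\eta,s'\xi)\,\ud s\,\ud s' .
\]
The operator $T$ commutes with multiplication by $\eta\xi$. Hence
\[
\p_\eta\p_\xi\big((\eta\xi)^{2j+2}\psi_{j+1}\big)=-\eta\xi\,T\big((\eta\xi)^{2j}\psi_j\big),
\]
and $\psi=\sum_{j\geq0}(\eta\xi)^{2j}\psi_j$ is a formal solution.

To prove convergence, take a polydisc of radius $R$ about a point $(t_0,0,0)$ on which $\psi_0$ and the coefficients of $T$ are holomorphic and bounded. To estimate $\psi_j$, shrink the radius $j$ times, each time by $R/2j$. By Cauchy's estimates, each application of $T$ costs a factor at most $Cj^2$. The $i$-th integration gains a factor $(2i)^{-2}$. On the polydisc of radius $R/2$ we obtain
\[
\sup|\psi_j|\leq\frac{(Cj^2)^j}{4^j(j!)^2}\sup|\psi_0|\leq C_1^{\,j}\sup|\psi_0| .
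\]
So the series converges for small $|\eta\xi|$.

The recursion does not depend on the coordinates $t$ or on the choice of $\eta$, so the local sums patch together. For real $t$ and $\xi=\bar\eta$, the sum is real and odd, and it equals $\RRe(b\eta^3)+O(|\eta|^7)$. Take $f_0=J^{-1/2}\psi$.
\end{proof}

From now on $r_0$ is so small that $f_0$ is defined on $U_{7r_0}$.

\subsection{Approximation by solutions of polynomial growth}

Choose $R$ with $U_{8r_0}\subset\{|x|<R\}$, and trivialize $L$ outside this ball. Let $\chi_\infty$ be a cut-off that vanishes near $\{|x|\leq R\}$ and equals $1$ near $\{|x|\geq2R\}$. Write $G=G_\iota$. For a harmonic polynomial $P$, the section
\[
f_P=\chi_\infty P-G\Delta(\chi_\infty P)
\]
is $\Z_2$-harmonic, depends linearly on $P$, and satisfies \eqref{E_asym}.

\begin{prop}\label{P_runge}
There are $c,C>0$ such that, for every $d$, some harmonic polynomial $P$ of degree at most $d$ satisfies
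\[
\|f_P-f_0\|_{L^2(U_{4r_0})}\leq Ce^{-cd}.
\]
\end{prop}

\begin{proof}
Let $\mu\in L^2(U_{4r_0};L)$ be a unit vector orthogonal to all $f_P$ with $\deg P\leq d$. By duality, it suffices to show that $|\int\mu f_0|\leq Ce^{-cd}$.

Extend $\mu$ by zero and put $\varphi=G\mu$. Then $\|\varphi\|_\DD\leq C$, and $\varphi$ is harmonic outside $\overline{U_{4r_0}}$. For $|x|\geq R$, expand in spherical harmonics:
\[
\varphi=\sum_{j\geq0}|x|^{2-n-j}Y_j(x/|x|).
\]
Take $P=|x|^jY_j(x/|x|)$ with $j\leq d$. The symmetry of $G$ and Green's formula give
\begin{align*}
0=\int\mu f_P=-\int\varphi\,\Delta(\chi_\infty P)
&=-\int_{|x|=2R}(\varphi\,\p_\nu P-P\,\p_\nu\varphi)\\
&=-(2j+n-2)\|Y_j\|^2_{L^2(S^{n-1})}.
\end{align*}
So $Y_j=0$ for $j\leq d$. Consequently $\|\varphi\|_{L^2(2R<|x|<3R)}\leq C2^{-d}$.

Because $\Sigma$ has codimension two, the open set $\R^n\setminus\overline{U_{4r_0}}$ is connected. The bundle $L$ is trivial on every ball in it. Applying the three spheres inequality for harmonic functions along finitely many fixed chains of such balls, we obtain
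\[
\|\varphi\|_{L^2(U_{6r_0}\setminus U_{5r_0})}\leq Ce^{-cd}.
\]
Let $\chi_2$ equal $1$ on $U_{5r_0}$ and be supported in $U_{6r_0}$. Then $\chi_2f_0\in\DD$, and $\Delta(\chi_2f_0)$ is supported in $U_{6r_0}\setminus U_{5r_0}$. Therefore
\[
\Big|\int\mu f_0\Big|=\Big|\int\varphi\,\Delta(\chi_2f_0)\Big|\leq Ce^{-cd}.\qedhere
\]
\end{proof}

\subsection{Moving the branching set}

The functions $f_P$ need not satisfy $A\equiv0$. We correct this by a Newton iteration on shrinking complex domains. Fix a cut-off $\chi$ equal to $1$ on $U_{2r_0}$ and supported in $U_{3r_0}$.

\begin{prop}\label{P_newton}
Let $f_0$ be any non-degenerate $\Z_2$-harmonic function on $U_{4r_0}$ with branching set $\Sigma$. There are $\lambda_0,C_l>0$ with the following property. Suppose $f_1$ is $\Z_2$-harmonic on $\R^n$ with branching set $\Sigma$, and
\[
\lambda:=\|f_1-f_0\|_{L^2(U_{4r_0})}\leq\lambda_0 .
\]
Then there is an analytic embedding $\gamma$ with $\|\gamma-\iota\|_{C^l}\leq C_l\lambda$ for all $l$. There is also a non-degenerate $\Z_2$-harmonic function $f$ on $\R^n$ with branching set $\gamma(\Sigma)$ and $f-f_1=O(|x|^{2-n})$.
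\end{prop}

\begin{proof}
Put $\rho_0=\Delta(\chi f_0)$ and $\rho=\Delta(\chi f_1)$. Both vanish outside $S$, and interior estimates give $\|\rho-\rho_0\|\leq C\lambda$. Since $G\rho_0=\chi f_0$, we have $A(0,\rho_0)=0$, and $B^\pm(0,\rho_0)$ vanish nowhere on $\Sigma$.

By \eqref{E_1}, we can choose $\delta\leq\delta_0$ and $\beta>0$ with $|B^\pm(0,\rho_0)|\geq2\beta$ on $\Omega_\delta$. By \eqref{E_1} and \eqref{E_2}, there is $\varepsilon_1\in(0,\varepsilon/8)$ such that, if $\lambda_0$ is small,
\begin{equation}\label{E_lower}
|B^\pm(v,\rho)|\geq\beta\ \text{ on }\Omega_\sigma\qquad\text{whenever }\sigma\leq\delta\text{ and }|v|_\sigma\leq\varepsilon_1 .
\end{equation}

Keep $\rho$ fixed. Set $\sigma_j=\delta(1+2^{-j})/2$ and $v_0=0$. Given $v_j$, let $w_j$ be the normal vector field along $\iota+v_j$ with
\[
w_j^\pm=-\frac{2A^\pm(v_j)}{3B^\pm(v_j)},
\]
and put $v_{j+1}=v_j+w_j$. The field $w_j$ is real on $\Sigma$ and does not depend on the choice of $\eta$. It satisfies $A(v_j)+\frac32B(v_j)\star w_j=0$.

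Let $a_j=\|A(v_j)\|_{\sigma_j}$. By \eqref{E_1}, applied to $\rho-\rho_0$, we have $a_0\leq C\lambda$. As long as $|v_j|_{\sigma_j}\leq\varepsilon_1$, inequalities \eqref{E_lower} and \eqref{E_cauchy} give
\[
|w_j|_{\sigma_{j+1}}+|A(v_j)|_{\sigma_{j+1}}\leq C2^{jk}a_j .
\]
If the right side is less than $\varepsilon/8$, then \eqref{E_3} gives
\[
a_{j+1}\leq C_14^{jk}a_j^2 .
\]
Take $\lambda_0$ so small that $C_1a_0\leq4^{-k}$. By induction,
\[
a_j\leq4^{-jk}a_0,\qquad |w_j|_{\sigma_{j+1}}\leq C2^{-jk}a_0 .
\]
After decreasing $\lambda_0$ once more, these bounds preserve both smallness conditions at every step.

Thus $v_j$ converges in $|\cdot|_{\delta/2}$ to some $v$ with $|v|_{\delta/2}\leq C\lambda$. By \eqref{E_2}, $A(v,\rho)=0$. By \eqref{E_lower}, $B^\pm(v,\rho)$ vanish nowhere. Put $\gamma=\iota+v$. Cauchy's estimates give the $C^l$ bounds. Finally, define
\[
f=(1-\chi)f_1+(G_\gamma\rho)\circ\Phi_\gamma^{-1}.
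\]
This makes sense because the first term vanishes on $U_{2r_0}$, and $\Phi_\gamma$ is the identity outside that set. We have $\Delta f=-\rho+\rho=0$. Near $\gamma(\Sigma)$ only the second term is present, so $f$ is non-degenerate. Near infinity, $f-f_1=G_\gamma\rho=O(|x|^{2-n})$.
\end{proof}

\subsection{Construction of the non-degenerate functions}\label{S_34}

\begin{proof}[Proof of Theorem \ref{T_main}]
Suppose first that $\Sigma$ is admissible and analytic. Take $f_0$ from Proposition \ref{P_local} and $P$ from Proposition \ref{P_runge}. For large $d$, Proposition \ref{P_newton} applies to $f_1=f_P$, with $\lambda\leq Ce^{-cd}$. This proves the last assertion of the theorem.

Admissibility is invariant under isotopy. By Whitney's approximation theorem, every compact smooth submanifold is a $C^\infty$ limit of analytic ones (see \cite{Hir76}). Hence (1) implies (3). Clearly (3) implies (2). Also (2) implies (1), since $B$ is a nowhere vanishing section of $N^{-3/2}$.

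Now let $\Sigma$ be oriented. Alexander duality gives a map $\Theta:\R^n\setminus\Sigma\to S^1$ of degree one on each meridian. On the boundary of a tubular neighborhood, $\Theta$ is homotopic to a fibrewise isometry. So there is a global normal coordinate $\zeta$ with $\zeta/|\zeta|$ homotopic to $\Theta$. The monodromy of $L$ is the reduction of $[\Theta]$ modulo two. Therefore $\RRe(\zeta^{3/2})$ is a globally defined section of $L$ near $\Sigma$, and $\Sigma$ is admissible.
\end{proof}

\section{Asymptotic behavior at infinity}\label{S_4}

The smallness condition in Proposition \ref{P_newton} involves only a neighborhood of $\Sigma$. This leaves the top degree term of $P$ free.

\begin{proof}[Proof of Proposition \ref{P_main}]
We may assume that $\Sigma$ is analytic. Take $f_0$ from Proposition \ref{P_local}. Choose $\lambda_1\leq\lambda_0$ so that the submanifolds produced by Proposition \ref{P_newton} lie in $\mathcal N$ when $\lambda\leq\lambda_1$. Fix $P$ with $\|f_P-f_0\|_{L^2(U_{4r_0})}<\lambda_1$, and put $d_0=\deg P+1$.

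Let $Q$ have degree $d\geq d_0$. For small $a>0$, Proposition \ref{P_newton} applies to $f_1=f_P+af_Q$. Dividing the resulting function by $a$, we get a non-degenerate function
\[
f=Q+a^{-1}P+O(|x|^{2-n}).
\]
It follows that $s^df(x/s)=Q(x)+O(s)$ on compact subsets of $\R^n\setminus\{0\}$.

If $\Sigma$ is an ellipsoid in a hyperplane, \cite[Theorem 1.1]{Yan25a} provides a non-degenerate function $f_0$ on $\R^n$ with branching set $\Sigma$ that satisfies \eqref{E_asym} with $\deg P=2$. The same argument with $f_1=f_0+af_Q$ gives $d_0=3$.
\end{proof}

\begin{remark}
In particular, every nonzero homogeneous harmonic polynomial of degree at least three is the leading term of a non-degenerate function with nonempty compact branching set. By contrast, a non-degenerate quadratic form occurs only if its index is $1$ or $n-1$ \cite{LMZ26}.
\end{remark}

\section{Analytic submanifolds that are not branching sets}\label{S_5}

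We now prove Theorem \ref{T_non}. The idea is that $A(v,\rho)$ extends to every complex tube on which $v$ is small, while a generic perturbation of $v$ does not. We first reduce to the case $B\not\equiv0$.

\begin{lemma}\label{L_order}
Let $f\not\equiv0$ be $\Z_2$-harmonic on $\R^n$ with $A\equiv0$, and let $\Sigma_1$ be a component of its branching set. Then some derivative $\p^\alpha f$, $|\alpha|\geq0$, is $\Z_2$-harmonic near $\Sigma_1$, with $A\equiv0$ and $B\not\equiv0$ on $\Sigma_1$.
\end{lemma}

\begin{proof}
If $A\equiv B\equiv0$ on $\Sigma_1$, then $f=O(r^{5/2})$ there. Interior estimates give $\nabla f=O(r^{3/2})$ and $\nabla^2f=O(r^{1/2})$. So each $\p_if$ is again $\Z_2$-harmonic near $\Sigma_1$ with $A\equiv0$.

If the lemma fails, it follows by induction that all derivatives of $f$ are $\Z_2$-harmonic on a fixed tube around $\Sigma_1$ and vanish on $\Sigma_1$. Apply Caccioppoli's inequality $j$ times, and then the mean value inequality to the subharmonic function $|\nabla^jf|^2$. This gives $|\nabla^jf|\leq(Cj)^j$ on a smaller fixed tube, for all $j\geq1$.

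Taylor's formula along normal segments now gives $|f|\leq(Cjr)^j/j!$. For small $r$ this tends to zero as $j\to\infty$. So $f$ vanishes near $\Sigma_1$. Since the complement of the branching set is connected, $f\equiv0$, which is a contradiction.
\end{proof}

We may assume that $\Sigma$ is analytic, and we use the notation of Section \ref{S_2}. Fix a component $\Sigma_1$, and let $\Omega^1_\sigma$ be the component of $\Omega_\sigma$ containing it. Put $\delta=\delta_0/2$.

Let $Y_0$ be the space of maps $v:\Sigma\to\R^n$ with $\|v\|_{\delta_0}<\infty$. Let $Y$ be its closure in the Banach space of maps with $|v|_\delta<\infty$, and let
\[
\mathcal U=\{v\in Y:|v|_\delta<\varepsilon/16\}.
\]
For an integer $m\geq1$, let $Z_m$ be the set of $v\in\mathcal U$ for which there is a real $\rho$ with
\[
\|\rho\|\leq1,\qquad A(v,\rho)=0,\qquad \sup_{\Sigma_1}|B(v,\rho)|\geq1/m .
\]

\begin{prop}\label{P_baire}
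Each $Z_m$ is nowhere dense in $Y$.
\end{prop}

\begin{proof}
Suppose the closure of $Z_m$ contains an open ball. We may take its center $v_0$ in $Y_0\cap\mathcal U$. The quantity $|v_0|_\sigma$ is continuous in $\sigma<\delta_0$. So there is $\delta'\in(\delta,\delta_0)$ with $|v_0|_{\delta'}<\varepsilon/8$.

\smallskip
\emph{Step 1: oscillating perturbations.} Let $H$ be a real linear function that is not constant on $\Sigma_1$. As in Section \ref{S_2}, we also write $H$ for the holomorphic extension of $H\circ\pi$. Put
\[
M(\sigma)=\sup_{\Omega_\sigma^1}|\IIm H|,\qquad \omega(\sigma)=M(\delta)-M(\sigma).
\]
The function $M$ is continuous. By the maximum principle it is positive and strictly increasing.

Choose a nonzero vector $\mathbf n\in\R^n$ that is normal to $(\iota+v_0)(\Sigma_1)$ at some point. Define $W_j\in Y_0$ to be zero off $\Sigma_1$, and
\[
W_j=j^{-k-1}e^{-jM(\delta)}\cos(jH)\,\mathbf n\quad\text{on }\Sigma_1 .
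\]
Then $|W_j|_\sigma\leq Cj^{-1}e^{-j\omega(\sigma)}$ for $\sigma\leq\delta$. In particular $v_0+W_j$ lies in the ball for large $j$. Hence there are $v_0+w_j\in Z_m$ with $|w_j-W_j|_\delta\leq e^{-j^2}$. They satisfy
\begin{equation}\label{E_wj}
|w_j|_\sigma\leq Ce^{-j\omega(\sigma)}\qquad(\sigma\leq\delta).
\end{equation}
Let $\rho_j$ be the corresponding sources, so that $A(v_0+w_j,\rho_j)=0$. Put
\[
A_j=A(v_0,\rho_j),\qquad B_j=B(v_0,\rho_j).
\]

\smallskip
\emph{Step 2: $A_j$ is exponentially small on $\Omega_\delta$.} By \eqref{E_1}, $\|A_j\|_{\delta'}+\|B_j\|_{\delta'}\leq C$. By \eqref{E_2} and \eqref{E_wj} at radius $\delta/2$, we have for large $j$
\begin{equation}\label{E_real}
\sup_\Sigma|A_j|\leq Ce^{-j\omega(\delta/2)},\qquad \sup_{\Sigma_1}|B_j|\geq\frac1{2m}.
\end{equation}
Write a point of $\Omega_\delta$ as $x+\tau_1+\II\tau_2$, with $x\in\Sigma$, $\tau_1,\tau_2\in\R^n$ and $|\tau_1+\II\tau_2|<\delta$. The function $s\mapsto A_j(x+\tau_1+s\tau_2)$ is holomorphic and bounded by $C$ on the $(\delta'-\delta)/\delta$-neighborhood of the segment $[0,\II]$. For real $s$ it obeys the first bound in \eqref{E_real}. By the two-constants theorem, there is $\kappa>0$ such that
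\begin{equation}\label{E_small}
\|A_j\|_\delta\leq Ce^{-\kappa j}.
\end{equation}

\smallskip
\emph{Step 3: $B_j$ tends to zero.} Fix $\sigma<\delta$ so close to $\delta$ that $\omega=\omega(\sigma)$ satisfies $2\omega\leq\kappa$ and $\omega\leq M(\sigma)$. By \eqref{E_3},
\[
\|B_j\star w_j\|_\sigma\leq C\|A_j\|_\sigma+C|w_j|_\sigma\big(|A_j|_\sigma+|w_j|_\sigma\big).
\]
Using \eqref{E_cauchy}, \eqref{E_wj} and \eqref{E_small}, we deduce that
\[
\|B_j\star W_j\|_\sigma\leq Ce^{-2j\omega}.
\]
Consider the nonempty open set
\[
\mathcal O=\{z\in\Omega^1_\sigma:|\IIm H(z)|>M(\sigma)-\omega/2\}.
\]
On $\mathcal O$ we have $|\cos(jH)|\geq\sinh(j|\IIm H|)\geq\frac14e^{j(M(\sigma)-\omega/2)}$ for large $j$. Therefore
\[
|B_j\star\mathbf n|\leq Cj^{k+1}e^{-j\omega/2}\longrightarrow0\quad\text{on }\mathcal O .
\]
By Montel's theorem, a subsequence of $B_j$ converges locally uniformly on $\Omega^1_\sigma$ to some $B_\infty$. The product $B_\infty\star\mathbf n$ vanishes on $\mathcal O$, hence on all of $\Omega^1_\sigma$. Near the point where $\mathbf n$ is normal, both $\mathbf n^+$ and $\mathbf n^-$ are nonzero. So $B_\infty$ vanishes there, and hence identically. This contradicts the second bound in \eqref{E_real}.
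\end{proof}

\begin{proof}[Proof of Theorem \ref{T_non}]
By Proposition \ref{P_baire} and Baire's theorem, there are $v\in\mathcal U\setminus\bigcup_mZ_m$ with $|v|_\delta$ arbitrarily small. Put $\gamma=\iota+v$. The submanifold $\Sigma'=\gamma(\Sigma)$ is analytic and as close to $\Sigma$ in $C^\infty$ as we wish.

Suppose $f\not\equiv0$ is $\Z_2$-harmonic on $\R^n$ with branching set $\Sigma'$ and $A\equiv0$. Choose $\p^\alpha f$ by Lemma \ref{L_order} for the component $\gamma(\Sigma_1)$. Let $u$ equal $\chi\,\p^\alpha f$ on the component of $U_{3r_0}$ containing $\Sigma_1$, and zero elsewhere. Then $\rho=\Delta u$ vanishes outside $S$, and $u\circ\Phi_\gamma=G_\gamma\rho$. Thus $A(v,\rho)=0$, while $B(v,\rho)\not\equiv0$ on $\Sigma_1$. After normalizing $\rho$, we find that $v\in Z_m$ for some $m$. This is a contradiction.
\end{proof}

\end{document}
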